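\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\DeclareMathOperator{\tr}{tr}

\title[The uncomputability of zero-error capacities]{Higher-rank numerical ranges and the uncomputability of zero-error capacities of quantum channels}
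\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The joint higher-rank numerical ranges of a tuple of Hermitian matrices describe the exact error-correcting codes of a quantum channel. We show that the growth rate, under tensor powers, of the largest rank with a nonempty range cannot be computed, even up to an additive constant and even for Pauli matrices. This rate is the zero-error quantum capacity. We deduce the same for the zero-error classical capacity of a quantum channel, that is, for the Shannon capacity of a non-commutative graph.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{joint rank-$k$ numerical range} of a tuple $\bA=(A_1,\dots,A_m)$ of Hermitian matrices is
\[
\Lambda_k(\bA)=\{\mu\in\R^m:\text{some rank-$k$ orthogonal projection $P$ has }PA_iP=\mu_iP\text{ for all }i\}.
\]
For $m=2$ this is the higher-rank numerical range of $A_1+\sqrt{-1}A_2$, introduced by Choi, Kribs and \.Zyczkowski \cite{CKZ}. That set is convex \cite{Woe} and is an intersection of explicit halfplanes \cite{LS}. Ni\~no-Cortes and Vinzant \cite{NV} described its algebraic boundary and gave an algorithm that computes it. For larger $m$ convexity is lost \cite{LP}, but $\Lambda_k(\bA)$ is still semialgebraic, so quantifier elimination decides whether it is empty.

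Emptiness is what matters for error correction. Suppose that a channel has Kraus operators $E_i$ and that the products $E_i^*E_j$ have the same span as $I,A_1,\dots,A_m$. By the theorem of Knill and Laflamme \cite{KL}, the largest dimension of an exact quantum code is
\[
\kappa(\bA)=\max\{k:\Lambda_k(\bA)\neq\emptyset\}.
\]
If the compressions need only be simultaneously diagonal, we obtain the number $\alpha(\bA)$ of classical messages that can be sent without error. It is the largest size of an orthonormal set $\{v_i\}$ with $v_i^*A_lv_j=0$ for all $l$ and all $i\neq j$.

A channel is normally used many times. Put $A_0=I$ and let $\bA^{\otimes N}$ be the tuple of all products $A_{i_1}\otimes\dots\otimes A_{i_N}$ with $0\le i_j\le m$. The \emph{zero-error quantum and classical capacities} are
\[
Q_0(\bA)=\lim_{N\to\infty}\tfrac1N\log_2\kappa(\bA^{\otimes N})
\quad\text{and}\quad
C_0(\bA)=\lim_{N\to\infty}\tfrac1N\log_2\alpha(\bA^{\otimes N}).
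\]
Tensor products of codes are codes, so both limits exist and are suprema. See Duan, Severini and Winter \cite{DSW}, who call the span of $I,A_1,\dots,A_m$ a non-commutative graph. The limit is needed even for one matrix.

\begin{example}
For $A=\operatorname{diag}(-3,-1,1,3)$ we have $\Lambda_2(A)=[-1,1]$ and $\Lambda_3(A)=\emptyset$, so $\kappa(A)=2$. Label the standard basis of $\mathbb C^4\otimes\mathbb C^4$ by pairs $(a,b)$ of eigenvalues. The Hermitian forms of $A\otimes I$, $I\otimes A$ and $A\otimes A$ all vanish at
\[
\sqrt3\,\ket{-1,-3}+\sqrt2\,\ket{-3,3}+\sqrt3\,\ket{3,1}.
\]
They also vanish at the three vectors obtained by repeating $(a,b)\mapsto(-b,a)$, and at $\sum_{a,b=\pm1}\ket{a,b}$. These five vectors have disjoint supports. Hence $\kappa(A^{\otimes2})\ge5>\kappa(A)^2$.
\end{example}

For classical channels, $C_0$ is the Shannon capacity of a graph \cite{Sha}, whose computability is an old open question. Alon and Lubetzky \cite{AL} showed that no fixed number of powers approximates it. For quantum channels, Beigi and Shor \cite{BS} proved that the one-shot problem is QMA-complete, and Cubitt, Chen and Harrow \cite{CCH} showed that two channels with $C_0=0$ can have a product with $C_0>0$. Undecidability is known for one-shot zero-error capacities assisted by unbounded entanglement \cite{BMZ,DM} and for capacities of channels with memory \cite{EP}. Boche and Deppe \cite{BD} proved uncomputability when the channel entries are given as computable reals, where one cannot test whether an entry is zero. None of these results covers the unassisted zero-error capacities of a memoryless channel that is given exactly. In this paper we show that both are uncomputable.

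\begin{theorem}\label{thm:main}
There is an algorithm that takes a Turing machine and returns tuples $\bA,\bB$ of Pauli matrices and integers $r,r'$ with the following properties.
\begin{itemize}
\item[(i)] If the machine halts, then $Q_0(\bA)\ge r+1$ and $C_0(\bB)\ge r'+1$.
\item[(ii)] If it does not halt, then $Q_0(\bA)\le r$ and $C_0(\bB)\le r'$.
\end{itemize}
\end{theorem}

It follows that neither capacity can be approximated within any additive constant, and that no computable hierarchy of upper bounds converges to either one (Corollary~\ref{cor:no}). This holds even for channels whose vanishing-error quantum capacity is known exactly (Example~\ref{ex:channel}). The number and size of our matrices depend on the machine. We do not settle the case of ordinary graphs, or the decidability of $Q_0>0$ and $C_0>0$.

We start from the theorem of Bowen, Chapman, Lubotzky and Vidick \cite{BCLV,BCV} that one cannot decide whether permutations of a finite set can obey given local rules, even approximately. This is recalled in Section~\ref{sec:prelim}. In our reduction the permuted points are distributed over the tensor factors. Section~\ref{sec:tests} relates nonempty numerical ranges to systems of inequalities between linear maps over $\F_2$. Section~\ref{sec:construction} builds such a system from the local rules. Section~\ref{sec:recover} is the main step: it recovers permutations from any approximate solution. Section~\ref{sec:classical} reduces $Q_0$ to $C_0$. The algorithm is assembled in Section~\ref{sec:algorithms}, and Section~\ref{sec:examples} has two examples.

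Several tools are borrowed. Group relations were encoded in information inequalities by K\"uhne and Yashfe \cite{KY} and by Li \cite{Li}. Our rank arguments are in the spirit of Haemers \cite{Hae}. The shared offsets in Section~\ref{sec:construction} resemble those used in garbled circuits \cite{KS}, and the rounding in Section~\ref{sec:recover} uses the long code test of \cite{BGS}.

\section{Preliminaries from coding theory and group theory}\label{sec:prelim}

\subsection{Notation}
Logarithms are in base two and $[n]=\{1,\dots,n\}$. The space of $\nu$ qubits has an orthonormal basis $\ket x$ indexed by $\F_2^\nu$. For $u,v\in\F_2^\nu$ put
\[
X^v\ket x=\ket{x+v}\quad\text{and}\quad Z^u\ket x=(-1)^{u\cdot x}\ket x.
\]
A \emph{Pauli matrix} is a tensor product of the Hermitian matrices $I,\sigma_x,\sigma_y,\sigma_z$. Each is a multiple of exactly one $X^vZ^u$, and together they form an orthogonal basis of the matrix space. We call the $N$ factors of a tensor power \emph{sites}.

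\subsection{Existence of codes}
The first statement is the standard Gilbert--Varshamov argument for stabilizer codes \cite{CRSS}.

\begin{lemma}\label{lem:GV}
Let $0\le l\le\nu$, and let $\mathcal E$ be a set of fewer than $2^l$ non-identity Pauli matrices on $\nu$ qubits. Some projection $P$ of rank $2^{\nu-l}$ has $PEP=0$ for all $E\in\mathcal E$.
\end{lemma}

\begin{proof}
Pauli matrices commute or anticommute according to a symplectic form on $\F_2^{2\nu}$. Choose an isotropic subspace $W$ of dimension $l$ uniformly at random. The symplectic group is transitive on nonzero vectors, so each lies in $W^\perp$ with probability at most $2^{-l}$. Hence, for some $W$, every $E\in\mathcal E$ anticommutes with a Pauli matrix indexed by $W$. Let $P$ project onto a joint eigenspace of the matrices indexed by $W$.
\end{proof}

\begin{theorem}[{\cite{KLV}, \cite[Proposition 2.4]{LP}}]\label{thm:KLV}
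If the $n\times n$ Hermitian matrices $I,A_1,\dots,A_m$ span a space of dimension at most $D$, then $\kappa(\bA)\ge n/D^2$.
\end{theorem}

\subsection{Permutation systems}
Let $F(S)$ denote the free group on $S$. Groups act on the right.

\begin{theorem}[\cite{BCLV,BCV}]\label{thm:AL}
From a Turing machine one can compute finite sets $S$ and $K\subset F(S)$, a family $\mathcal D$ of subsets of $K$, and a rational $\delta_0\in(0,1]$ such that the following hold.
\begin{itemize}
\item[(i)] If the machine halts, some action of $F(S)$ on a nonempty finite set has $\operatorname{Stab}(j)\cap K\in\mathcal D$ at every point $j$.
\item[(ii)] Otherwise, in every such action this fails for at least a fraction $\delta_0$ of the points.
\end{itemize}
\end{theorem}

This is the main theorem of \cite{BCV} composed with the second main theorem of \cite{BCLV}, which turns a tailored game into a subgroup test with perfect completeness and an explicit loss in soundness. We have replaced the finitely many challenges of that test by their conjunction. We need a version that allows arbitrary maps and has only one negative condition.

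\begin{definition}
A \emph{permutation system} consists of a finite alphabet $\Sigma$, a letter $J\in\Sigma$, a finite set $\cR$ of nonempty words in $\Sigma$ of total length at least two, and a nonempty family $\cC$ of subsets of $\Sigma$. Given maps $\pi_a:[n]\to[n]$ for $a\in\Sigma$, a point $j$ is \emph{good} if
\begin{itemize}
\item[(a)] $\pi_{a_m}\circ\dots\circ\pi_{a_1}(j)=j$ for every word $(a_1,\dots,a_m)\in\cR$,
\item[(b)] for some $C\in\cC$ we have $\pi_a(j)=j$ for all $a\in C$, and
\item[(c)] $\pi_J(j)\neq j$.
\end{itemize}
Other points are \emph{bad}. A \emph{solution} is a family of permutations $\pi_a$ of some $[n]$, $n\ge1$, that has no bad points and in which $\pi_J$ is an involution.
\end{definition}

\begin{corollary}\label{cor:perm}
From a Turing machine one can compute a permutation system and a rational $\delta\in(0,1]$ with the following properties. If the machine halts, the system has a solution. Otherwise every family of maps on $[n]$ has at least $\delta n$ bad points.
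\end{corollary}

\begin{proof}
We may assume $\mathcal D\neq\emptyset$, since otherwise we can use $K=\{1\}$ and $\mathcal D=\{\emptyset\}$. Add new generators $J$ and $z_{w,i}$ for $w\in K$ and $i\in[3]$. Let $\cC$ consist of the sets
\[
D\cup\bigcup_{w\in K\setminus D}\{z_{w,i(w)},\ wz_{w,i(w)}w^{-1}J^{-1}\},
\qquad D\in\mathcal D,\quad i:K\setminus D\to[3].
\]
In any action, a point $j$ that is fixed by such a set and moved by $J$ has $\operatorname{Stab}(j)\cap K=D$. Let $\Sigma$ consist of all generators, their inverses, and all elements of members of $\cC$. For each $a\in\Sigma$ with reduced expression $s_1\cdots s_m$, put $(a,s_m^{-1},\dots,s_1^{-1})$ in $\cR$.

Suppose the machine halts, and let $Y$ be the set in Theorem~\ref{thm:AL}(i). For $w\in K$ choose $\chi_w:Y\to[3]$ with $\chi_w(jw)\ne\chi_w(j)$ whenever $jw\ne j$. On $Y\times\F_2$, let $S$ act on the first coordinate and let $J$ change the second. Let $z_{w,i}$ change the second coordinate exactly over the points $j$ with $\chi_w(j)\neq i$. Taking $i(w)=\chi_w(j)$ shows that this is a solution.

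Conversely, suppose that maps $\pi_a$ have $\epsilon n$ bad points. By (a), each $\pi_a$ is injective on the good points. For each generator $s$, extend this injection to a permutation. This defines an action in which $s$ and $s^{-1}$ agree with $\pi_s$ and $\pi_{s^{-1}}$, each outside $\epsilon n$ points. For $a=s_1\cdots s_m$, the composite of the maps for $s_m^{-1},\dots,s_1^{-1}$ then agrees with $a^{-1}$ outside $m\epsilon n$ points. By (a) and injectivity, $\pi_a$ agrees with $a$ outside $(m+1)\epsilon n$ points. So $\operatorname{Stab}(j)\cap K\in\mathcal D$ holds outside $(1+\sum_{w\in\cR}|w|)\epsilon n$ points. Take $\delta=\delta_0/(1+\sum_{w\in\cR}|w|)$.
\end{proof}

\subsection{Linear hash functions}
We need a family of linear hash functions whose seed is much shorter than its output.

\begin{lemma}\label{lem:hash}
Let $\rho$ be a positive integer and let $t$ exceed a suitable computable function of $\rho$. One can construct linear maps $\Gamma_\eta:\F_2^{\rho t^3}\to\F_2^{t^2}$, indexed by $2^t$ seeds $\eta$, with the following property. For any sets $Y_\eta$ of size at most $2^{(1-\frac1{2\rho})t^2}$, fewer than $2^{t^2}$ vectors $\xi$ satisfy $\Gamma_\eta(\xi)\in Y_\eta$ for all $\eta$.
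\end{lemma}

\begin{proof}
View $\xi$ as a polynomial of degree less than $D=\rho t^2$ over $\F_{2^t}$, and fix an irreducible polynomial $E$ of degree $D$. Let $H$ be the largest power of two with $H\le2^t/(2Dt)$. For $\eta\in\F_{2^t}$ put
\[
\Gamma_\eta(\xi)=\bigl((\xi^{H^i}\bmod E)(\eta)\bigr)_{0\le i<t}.
\]
This map is $\F_2$-linear because $H$ is a power of two, as observed in \cite{Che}. Guruswami, Umans and Vadhan \cite[Theorem 3.3]{GUV} prove that any $l\le H^t$ polynomials give at least $(2^t-(D-1)(H-1)t)\,l\ge2^{t-1}l$ distinct pairs $(\eta,\Gamma_\eta(\xi))$. So on any set of $H^t\le2^{t^2}$ polynomials, some $\Gamma_\eta$ takes at least $H^t/2$ values. This number is $2^{t^2-O(t\log(\rho t))}$, which exceeds $|Y_\eta|$ for large $t$.
\end{proof}

\section{The numerical ranges of a test system}\label{sec:tests}

In this section we pass from matrices to linear maps over $\F_2$.

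\begin{definition}
A \emph{test system} consists of an integer $d\ge1$ and a finite nonempty set $\Theta$ of \emph{tests}. Each test $\theta$ has two linear maps $f_\theta,e_\theta$ defined on $\F_2^d$ and an integer $c_\theta$. For $\theta\in\Theta^N$ we define maps on $(\F_2^d)^N$ and an integer by
\[
f_\theta=f_{\theta_1}\times\dots\times f_{\theta_N},\qquad
e_\theta=e_{\theta_1}\times\dots\times e_{\theta_N},\qquad
c_\theta=c_{\theta_1}+\dots+c_{\theta_N}.
\]
\end{definition}

For a probability distribution $p$ on $(\F_2^d)^N$, a vector $x$ with $p(x)>0$, and a map $f$, put
\[
h_x(f)=-\log p\{x':f(x')=f(x)\}.
\]
If $p$ is uniform on a subspace $\cX$ and $f$ is linear, then $h_x(f)=\dim f(\cX)$. Thus the two parts of the next theorem are nearly converse to each other.

\begin{theorem}\label{thm:tests}
Given a test system, let $s=\lceil\log|\Theta|\rceil+1$. One can compute a tuple $\bA$ of Pauli matrices and an integer $r\ge0$ such that the following hold for every $N$.
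\begin{itemize}
\item[(a)] If a subspace $\cX\subseteq(\F_2^d)^N$ has $\dim f_\theta(\cX)-\dim e_\theta(\cX)\ge c_\theta$ for all $\theta\in\Theta^N$, then $\kappa(\bA^{\otimes N})\ge2^{N(r+1)}$.
\item[(b)] If $\kappa(\bA^{\otimes N})\ge2^{Nr}$, then there is a distribution $p$ such that, with probability at least $1/2$, a vector $x$ drawn from $p$ satisfies
\begin{equation}\label{eq:admissible}
h_x(f_\theta)-h_x(e_\theta)\ge c_\theta-(2s+3)N\quad\text{for all }\theta\in\Theta^N.
\end{equation}
\end{itemize}
\end{theorem}

\begin{proof}
Put
\[
L=s+\max_{\theta\in\Theta}|c_\theta|,\qquad d'=d+2L,\qquad b=d'(d'+1),\qquad r=b+L-s-1.
\]
For $\theta\in\Theta$, extend the maps to $\F_2^{d'}=\F_2^d\times\F_2^{2L}$ by
\[
\tilde f_\theta(x,w)=(f_\theta(x),w_1,\dots,w_{L-c_\theta}),\qquad \tilde e_\theta(x,w)=e_\theta(x).
\]
Let $U_\theta=(\ker\tilde e_\theta)^\perp$. We use the same notation for products over $\theta\in\Theta^N$. A site has $d'$ main qubits and $b$ auxiliary qubits. The tuple $\bA$ consists of the Pauli matrices proportional to
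\[
X^vZ^u\otimes B,\qquad\text{where }v\in\ker\tilde f_\theta\text{ and }u\in U_\theta\text{ for some }\theta\in\Theta.
\]
Here $B$ is any Pauli matrix on the auxiliary qubits if $v\ne0$, and $B=I$ if $v=0$.

(a) Let $\tilde\cX=\cX\times\F_2^{2LN}$ and $\nu=\dim\tilde\cX$. For every $\theta\in\Theta^N$ we have
\[
\dim\tilde f_\theta(\tilde\cX)-\dim\tilde e_\theta(\tilde\cX)\ge NL.
\]
The span of the $\ket x$ with $x\in\tilde\cX$ is a space of $\nu$ qubits. The compression of $X^vZ^u$ to it is zero if $v\notin\tilde\cX$. Otherwise it is a multiple of the Pauli matrix indexed by $v$ and the functional $u|_{\tilde\cX}$, and it can be scalar only if $v=0$. For a fixed $\theta$, the number of such index pairs is
\[
|\tilde\cX\cap\ker\tilde f_\theta|\cdot|\tilde e_\theta(\tilde\cX)|\le2^{\nu-NL}.
\]
In total there are fewer than $2^{\nu-N(L-s)}$. Lemma~\ref{lem:GV} gives a projection $P_0$ of rank $2^{N(L-s)}$ that compresses each of our operators $X^vZ^u$ to a scalar, and to zero when $v\ne0$. Then $P_0\otimes I$ has rank $2^{N(r+1)}$ and compresses every member of $\bA^{\otimes N}$ to a scalar.

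(b) Let $P$ be a projection of rank $k\ge2^{Nr}\ge2^{N(b-1)}$ that compresses $\bA^{\otimes N}$ to scalars. Put $\mu(Y)=\tr(PY)/k$ for every matrix $Y$, so that $PYP=\mu(Y)P$ on the complex span of $\bA^{\otimes N}$. In particular, $\mu$ vanishes on each matrix of rank less than $k$ in that span. Define a distribution on $(\F_2^{d'})^N$ by $\tilde p(x)=\mu(\ket x\bra x\otimes I)$, and let $p$ be its marginal on $(\F_2^d)^N$.

Fix $\theta\in\Theta^N$. Call $v\in\ker\tilde f_\theta$ \emph{light} if it is nonzero on at most $N/d'$ sites. There are at most $2^N\cdot2^N$ light vectors. Suppose that $v$ is nonzero on $l>N/d'$ sites and that $u\in U_\theta$. Let $B$ be a rank-one projection on the auxiliary qubits of those sites, tensored with the identity on the others. Then $X^vZ^u\otimes B$ lies in the span of $\bA^{\otimes N}$ and has rank $2^{Nd'+(N-l)b}<k$. Summing over a resolution of the identity gives
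\begin{equation}\label{eq:vanish}
P(X^vZ^u\otimes I)P=0\qquad\text{if }u\in U_\theta\text{ and }v\in\ker\tilde f_\theta\text{ is not light}.
\end{equation}

From now on we omit the factor $\otimes I$. Let $E_y$ project onto the span of the $\ket x$ with $\tilde e_\theta(x)=y$. It is a linear combination of the $Z^u$ with $u\in U_\theta$. Write $P=WW^*$ with $W$ an isometry. For $v\in\ker\tilde f_\theta$ and $\mu(E_y)>0$, the matrix
\[
W_{v,y}=\mu(E_y)^{-1/2}X^vE_yW
\]
is also an isometry. By \eqref{eq:vanish}, the product $W_{v,y}^*W_{v',y'}$ is zero unless $v+v'$ is light. It is also zero unless $y'=y+\tilde e_\theta(v+v')$. So each row of the block Gram matrix has at most $4^N$ nonzero blocks, each of norm at most one. It follows that
\[
\sum_{v,y}W_{v,y}W_{v,y}^*\preceq4^NI.
\]
Taking the trace against $\ket{x_0}\bra{x_0}$ gives, for every $x_0$,
\[
\sum_{x\in x_0+\ker\tilde f_\theta}\frac{\tilde p(x)}{\mu(E_{\tilde e_\theta(x)})}\le\frac{4^N2^{Nb}}k\le2^{N(s+3-L)},
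\]
where terms with $\tilde p(x)=0$ are omitted.

A fiber of $(x,w)\mapsto f_\theta(x)$ is a union of $2^{NL-c_\theta}$ fibers of $\tilde f_\theta$. Hence the sum of $p(x)2^{h_x(e_\theta)}$ over any fiber of $f_\theta$ is at most $2^{N(s+3)-c_\theta}$. Multiplying by the probability of the fiber and summing over fibers, we find
\[
\mathbb E\,2^{h_x(e_\theta)-h_x(f_\theta)}\le2^{N(s+3)-c_\theta}.
\]
By Markov's inequality, \eqref{eq:admissible} fails for this $\theta$ with probability at most $2^{-Ns}$. There are at most $2^{N(s-1)}$ choices of $\theta$, which proves (b).
\end{proof}

Note the order of the quantifiers in (b). A single $x$ passes all tests, so the tests may be chosen after $x$ is known. Section~\ref{sec:recover} depends on this.

\section{A test system for permutations}\label{sec:construction}

Fix a permutation system $(\Sigma,J,\cR,\cC)$. Let $T$ be the set of all positions in the words of $\cR$, and let $T_0\subseteq T$ contain the first position of each word. For $\tau\in T$, write $a(\tau)$ for the letter at $\tau$ and $\tau^+$ for the cyclically next position in the same word.

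Put $G_0=\F_2^T$ and list its elements as $\gamma^1,\dots,\gamma^q$, where $q\ge4$. We define a directed graph on $G=G_0\sqcup\{o_1,\dots,o_q\}$. Each vertex of $G_0$ has an arc to every other vertex. The vertex $o_i$ has arcs to $\gamma^1,\dots,\gamma^i$ and to $o_{i+1},\dots,o_q$. We write $\gamma\to\gamma'$ for an arc and $\deg\gamma$ for the out-degree. For tuples, $\omega\to\omega'$ means that there is an arc in every coordinate.

\begin{lemma}\label{lem:digraph}
There is a directed walk of length three from any vertex of $G$ to any vertex. Every arc-preserving map $\phi:G^m\to G$ restricts to a coordinate projection on $G_0^m$.
\end{lemma}

\begin{proof}
To walk from $\gamma$ to $\gamma'$, step into $G_0$, then to a different vertex of $G_0\setminus\{\gamma'\}$, then to $\gamma'$.

There are no loops, and any two distinct vertices are joined by an arc. So an arc-preserving map $G\to G$ is injective, and hence an automorphism. The out- and in-degrees are $(2q-1,2q-i)$ at $\gamma^i$ and $(q,q+i-1)$ at $o_i$, so the automorphism is the identity. Thus $\phi(\gamma,\dots,\gamma)=\gamma$ for all $\gamma$. As $G_0$ is the out-neighborhood of $o_q$, we get $\phi(G_0^m)\subseteq G_0$. The restriction of $\phi$ is therefore a proper $q$-coloring of the $m$th categorical power of the complete graph $K_q$. By Greenwell and Lov\'asz \cite{GL}, for $q\ge3$ such a coloring depends on only one coordinate. Its values on the diagonal make it a projection.
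\end{proof}

Let $\rho=|G|+|\cC|+|\Sigma|$, take $t$ as in Lemma~\ref{lem:hash}, and put $M=t^3$. Each site consists of two \emph{points}, and $\bar\jmath$ denotes the other point at the site of $j$. With $N$ sites there are $n=2N$ points. Each point $j$ carries variables
\[
\Delta_{j,\tau},\ y_{j,\tau},\ y'_{j,\tau}\quad(\tau\in T),\qquad z_{j,a,\gamma},\ z'_{j,a,\gamma}\quad(a\in\Sigma,\ \gamma\in G),
\]
each taking values in $\F_2^M$. The variables at one site make up $\F_2^d$. A \emph{feature} is a sum of variables at one point. Set $\gamma_\tau=0$ for $\gamma\notin G_0$, and define tuples of features
\begin{align*}
V_{j,\gamma}&=\bigl((z_{j,a,\gamma})_{a\in\Sigma},\ (y_{j,\tau}+\gamma_\tau\Delta_{j,\tau})_{\tau\in T}\bigr),\\
\sigma_{j,a,\gamma}&=\bigl(z'_{j,a,\gamma},\ (y'_{j,\tau}+\gamma_{\tau^+}\Delta_{j,\tau})_{\tau:\,a(\tau)=a}\bigr),\\
D_j&=\bigl((z'_{j,a,\gamma}+z'_{j,a,0})_{a\in\Sigma,\,\gamma\in G\setminus\{0\}},\ (\Delta_{j,\tau})_{\tau\in T_0}\bigr).
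\end{align*}
The tuple $D_j$ has $\beta=|\Sigma|(|G|-1)+|\cR|$ features. A \emph{pattern} is an element $\omega\in G^n$, and its \emph{view} is $V_\omega=(V_{j,\omega_j})_{j\in[n]}$. Given $\omega$, each point $j$ has \emph{lists} of $|\Sigma|+2$ types:
\begin{equation}\label{eq:lists}
(\sigma_{j,a,\gamma})_{\gamma\in G}\ \text{ for each }a\in\Sigma,\qquad
\bigl((z'_{j,a,\omega_j})_{a\in C}\bigr)_{C\in\cC},\qquad
(z'_{j,J,\omega_{\bar\jmath}}).
\end{equation}
These have $|G|$, $|\cC|$ and $1$ entries, respectively. Each entry has at most $\rho$ features, so after padding with zeros it is an input for the maps $\Gamma_\eta$.

\begin{definition}[The test system $\cT_t$]\label{def:system}
A test chooses an arc $\omega_j\to\omega'_j$ for each of the two points $j$ of a site. The map $f$ outputs $V_{j,\omega_j}$ and the map $e$ outputs $V_{j,\omega'_j}$. For each point the test also chooses one of four options, which may add outputs and contribute to $c$.
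\begin{itemize}
\item[(0)] Add nothing and contribute $0$.
\item[(1)] Add $D_j$ to $f$ and contribute $\beta M$.
\item[(2)] Choose $a\in\Sigma$ and $\gamma\in G$. Add $z'_{j,a,\gamma}$ to $f$, add all $z'_{j,a,\gamma'}$ with $\gamma\to\gamma'$ to $e$, and contribute $(1-\deg\gamma)M$.
\item[(3)] Choose one of the lists $(\xi_1,\dots,\xi_l)$ of $j$ for $\omega'$, and seeds $\eta_1,\dots,\eta_l$. Add $\Gamma_{\eta_1}(\xi_1),\dots,\Gamma_{\eta_l}(\xi_l)$ to $e$ and contribute $-(l-1)t^2$.
\end{itemize}
\end{definition}

For a fixed permutation system, the number of tests is $2^{O(t)}$. Informally, option (1) asks that $D_j$ be unpredictable from the view, and option (3) asks that some entry of each list be predictable. Option (2) compares what the two views predict.

\begin{proposition}\label{prop:complete}
If the permutation system has a solution, then $\cT_t$ satisfies the hypothesis of Theorem~\ref{thm:tests}(a) for some $N$.
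\end{proposition}

\begin{proof}
Take the orbits of $\pi_J$ as sites, so that $\bar\jmath=\pi_J(j)$. Define $\cX$ by the equations
\[
z'_{j,a,\gamma}=z_{\pi_a(j),a,\gamma},\qquad
y'_{j,\tau}=y_{\pi_{a(\tau)}(j),\tau^+},\qquad
\Delta_{j,\tau}=\Delta_{\pi_{a(\tau)}(j),\tau^+}.
\]
Every word of $\cR$ acts trivially, so each cycle of $(j,\tau)\mapsto(\pi_{a(\tau)}(j),\tau^+)$ meets $[n]\times T_0$ exactly once. Thus all the $y$ and $z$, together with the $\Delta_{j,\tau}$ for $\tau\in T_0$, are free coordinates on $\cX$. For any pattern $\omega$, another set of free coordinates consists of $V_\omega$ and
\begin{equation}\label{eq:free}
\Delta_{j,\tau}\quad(\tau\in T_0),\qquad z'_{j,a,\gamma}\quad(\gamma\ne\omega_{\pi_a(j)}).
\end{equation}
In particular, all views have the same rank on $\cX$. Moreover, $\sigma_{j,a,\gamma}$ is part of $V_\omega$ on $\cX$ when $\gamma=\omega_{\pi_a(j)}$. Since every point is good, each list in \eqref{eq:lists} has an entry that is part of $V_\omega$.

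Modulo $V_\omega$, the outputs added to $f$ at different points use disjoint coordinates from \eqref{eq:free}. Their contributions to the rank of $f$ therefore add. The contributions to the rank of $e$ are subadditive, so we may check each point separately. Option (1) raises the rank of $f$ by $\beta M$. Option (3) raises that of $e$ by at most $(l-1)t^2$. In option (2), let $i=\pi_a(j)$. If $\omega_i\neq\gamma$, the rank of $f$ rises by $M$ and that of $e$ by at most $M\deg\gamma$. If $\omega_i=\gamma$, then $\gamma\to\omega'_i$, and the rank of $e$ rises by at most $M(\deg\gamma-1)$. In each case the difference is at least the contribution to $c$.
\end{proof}

\section{Recovering the permutations}\label{sec:recover}

Here we prove an approximate converse of Proposition~\ref{prop:complete}. Every constant hidden in $O(\cdot)$ depends only on the permutation system and can be computed from it. In particular, none depends on $t$, $N$ or $p$.

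\begin{theorem}\label{thm:sound}
From the permutation system one can compute $c_*$ with the following property. Suppose that $t\ge c_*$ and that the conclusion of Theorem~\ref{thm:tests}(b) holds for $\cT_t$, for some $N$ and $p$. Then there are maps $\pi_a$ on $n=2N$ points with at most $c_*n/t$ bad points.
\end{theorem}

Call $x$ \emph{admissible} if $p(x)>0$ and \eqref{eq:admissible} holds. For maps $A,B$, write
\[
h(B\mid A)=h_x(A,B)-h_x(A).
\]
This is nonnegative, satisfies the chain rule, and does not increase if $B$ is replaced by a function of $(A,B)$.

The error term in \eqref{eq:admissible} is $O(nt)$. So for admissible $x$, option (0) gives $h_x(V_\omega)\ge h_x(V_{\omega'})-O(nt)$ whenever $\omega\to\omega'$. By the walks in Lemma~\ref{lem:digraph}, all views have the same value of $h_x$ up to $O(nt)$. Now let $\omega\to\omega'$, and choose options at all points that add $F$ to $f$ and $E$ to $e$, with total contribution $c$. Then \eqref{eq:admissible} becomes
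\begin{equation}\label{eq:master}
h(F\mid V_\omega)-h(E\mid V_{\omega'})\ge c-O(nt).
\end{equation}
Every pattern can occur in either role.

\begin{lemma}\label{lem:typical}
Some admissible $x$ has the following properties, for all sets of features $A,B,B'$ and all patterns $\omega$.
\begin{itemize}
\item[(i)] $h(B\mid A,B')\le h(B\mid A)+O(n)$.
\item[(ii)] $h(B\mid A)\le M|B|+O(n)$.
\item[(iii)] For each type of list, one can select an entry $\xi_j$ from the list of every point $j$ so that $h((\xi_j)_j\mid V_\omega)=O(nt^2)$.
\end{itemize}
\end{lemma}

\begin{proof}
Expanding the conditional probabilities gives
\[
\mathbb E\,2^{h(B\mid A,B')-h(B\mid A)}\le1\quad\text{and}\quad\mathbb E\,2^{h(B\mid A)}\le2^{M|B|}.
\]
There are $2^{O(n)}$ sets of features. By Markov's inequality, with suitable constants, (i) and (ii) hold simultaneously outside an event of probability $1/8$.

For (iii), fix $\omega$ and a type of list, of length $l\le\rho$. Put $\ell=(1-\frac1{2\rho})t^2$. Given an admissible $x$, we visit the points in order. We maintain a tuple of maps $A$, initially $V_\omega$, and a set of points $I$, initially empty.

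At the point $j$, start with an empty tuple $B$. For each entry $\xi$ of the list in turn, find the first seed with
\[
h(\Gamma_\eta(\xi)\mid A,B)\ge\ell
\]
and append $\Gamma_\eta(\xi)$ to $B$. If this succeeds for all $l$ entries, append $B$ to $A$, put $j$ in $I$, and select the first entry. If some entry has no such seed, select that entry, discard $B$, and go to the next point.

At the end, the chain rule gives $h(A\mid V_\omega)\ge l\ell|I|\ge(l-\frac12)t^2|I|$. On the other hand, apply \eqref{eq:master} with $\omega$ as the second pattern, option (3) on $I$, and option (0) elsewhere. This gives $h(A\mid V_\omega)\le(l-1)t^2|I|+O(nt)$. Hence $|I|=O(n/t)$.

We next describe the values of the selected entries, given $p$ and $V_\omega(x)$, by a short string. At each point, record the number of successful steps with their seeds and hash values. This takes $O(nt^2)$ bits in total. For $j\in I$, record the selected entry in full, which takes $O(|I|M)=O(nt^2)$ bits in total.

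For $j\notin I$, the record determines the maps $A,B$ and their values at the moment the entry $\xi$ was selected. It therefore determines the set $Y_\eta$ of values of $\Gamma_\eta(\xi)$ whose conditional probability exceeds $2^{-\ell}$. We have $|Y_\eta|\le2^\ell$, and the actual value lies in $Y_\eta$ for every $\eta$. By Lemma~\ref{lem:hash}, a further $t^2$ bits specify the value of $\xi$.

Thus there is a bound $b=O(nt^2)$ with the following property. For a fixed selection and a fixed value of $V_\omega$, the admissible $x$ that produce this selection give at most $2^b$ values of the selected entries. Among these values, those of conditional probability below $2^{-b-u}$ have total conditional probability at most $2^{-u}$. There are $2^{O(n)}$ choices of pattern, type and selection. With a suitable $u=O(n)$, the admissible $x$ violating (iii) have probability at most $1/8$. The admissible vectors have probability at least $1/2$, so the lemma follows.
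\end{proof}

Fix such an $x$ for the rest of the section. Applying (iii) to the lists of the first kind gives elements $g_{j,a}(\omega)\in G$ with
\begin{equation}\label{eq:known}
h\bigl((\sigma_{j,a,g_{j,a}(\omega)})_{j,a}\mid V_\omega\bigr)=O(nt^2).
\end{equation}
Here the different letters are combined using the chain rule and (i). The next lemma shows that the view predicts little else among the $z'$.

\begin{lemma}\label{lem:count}
Let $\omega$ be a pattern.
\begin{itemize}
\item[(a)] If $B$ is a linearly independent set of features in the span of the $D_j$, then $h(B\mid V_\omega)\ge M|B|-O(nt)$.
\item[(b)] If $B$ is a set of variables $z'_{j,a,\gamma}$, exactly $l$ of which have $\gamma\ne g_{j,a}(\omega)$, then $|h(B\mid V_\omega)-Ml|=O(nt^2)$.
\item[(c)] If $\omega\to\omega'$ and $a\in\Sigma$, then $g_{j,a}(\omega)\to g_{j,a}(\omega')$ for all but $O(n/t)$ points $j$.
\end{itemize}
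\end{lemma}

\begin{proof}
(a) Complete $B$ to a basis of the span by a set $B'$ of $\beta n-|B|$ features. Using option (1) everywhere in \eqref{eq:master} gives $h(B,B'\mid V_\omega)\ge\beta nM-O(nt)$. Subtract $h(B'\mid V_\omega,B)$ and apply Lemma~\ref{lem:typical}(ii).

(b) Let $B_0$ be the set of all $z'_{j,a,g_{j,a}(\omega)}$. By \eqref{eq:known} and Lemma~\ref{lem:typical}(i), adding $B_0$ to $B$ changes $h(B\mid V_\omega)$ by $O(nt^2)$. The upper bound now follows from \eqref{eq:known} and Lemma~\ref{lem:typical}(ii). For the lower bound, $B\cup B_0$ determines $l$ independent sums $z'_{j,a,\gamma}+z'_{j,a,g_{j,a}(\omega)}$, to which (a) applies.

(c) Use option (2) at every point $j$, with $\gamma_j=g_{j,a}(\omega)$. Let $l$ be the number of points at which the claimed arc is missing. By (b), up to errors $O(nt^2)$ we have
\[
h(F\mid V_\omega)=0\quad\text{and}\quad h(E\mid V_{\omega'})=M\sum_j(\deg\gamma_j-1)+Ml.
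\]
Then \eqref{eq:master} gives $Ml=O(nt^2)$, and $M=t^3$.
\end{proof}

Part (c) forces most of the functions $g_{j,a}$ to read a single coordinate.

\begin{lemma}\label{lem:round}
Let $g_1,\dots,g_n:G^n\to G$. Suppose that whenever $\omega\to\omega'$, we have $g_j(\omega)\to g_j(\omega')$ for all but $\epsilon n$ indices $j$. Then there is a map $\pi:[n]\to[n]$ such that, for each $\omega\in G_0^n$, we have $g_j(\omega)=\omega_{\pi(j)}$ for all but $O(\epsilon n)$ indices $j$.
\end{lemma}

\begin{proof}
We say ``most $j$'' for all but $O(\epsilon n)$ indices. Fix $\omega\in G_0^n$, and identify maps $\psi:G_0\to G$ with elements of $G^q$. Since $G^q$ has $O(1)$ arcs, the map $\psi\mapsto g_j(\psi\circ\omega)$ preserves arcs for most $j$. By Lemma~\ref{lem:digraph}, on maps into $G_0$ it is then evaluation at some element of $G_0$. Taking $\psi$ to be the identity shows that this element is $g_j(\omega)$. So for most $j$,
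\begin{equation}\label{eq:natural}
g_j(\omega)\in G_0\quad\text{and}\quad g_j(\psi\circ\omega)=\psi(g_j(\omega))\ \text{ for all }\psi:G_0\to G_0.
\end{equation}

Identify $\F_2$ with a two-element subset of $G_0$. For $u\in\F_2^n$, let $\phi_j(u)=g_j(u)$ if this lies in $\F_2$, and let $\phi_j(u)=0$ otherwise. Since $q\ge4$, any $u,v\in\F_2^n$ can be written as $\psi_1\circ\omega$ and $\psi_2\circ\omega$ with $\psi_1,\psi_2:G_0\to\F_2$. Write $uv$ for the coordinatewise product. By \eqref{eq:natural}, for each pair $u,v$, most $j$ satisfy
\begin{equation}\label{eq:ring}
\phi_j(u+v)=\phi_j(u)+\phi_j(v),\qquad\phi_j(uv)=\phi_j(u)\phi_j(v),\qquad\phi_j(1,\dots,1)=1.
\end{equation}

Let $\epsilon_j$ be the probability that the first equation fails for uniform $u,v$, so that $\sum_j\epsilon_j=O(\epsilon n)$. By the analysis of the linearity test in \cite{BCHKS}, $\phi_j$ agrees with a linear form $\lambda_j$ on all but a fraction $\epsilon_j$ of $\F_2^n$. For fixed $u$ and uniform $v$, both $v$ and $u+v$ are uniform. Averaging the first equation of \eqref{eq:ring} over $v$ therefore shows that, for \emph{each} $u$, most $j$ have $\phi_j(u)=\lambda_j(u)$.

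It follows that \eqref{eq:ring} also holds with $\lambda_j$ in place of $\phi_j$, for each pair and most $j$. In particular, most $\lambda_j$ are nonzero. If $\lambda_j$ involves at least two coordinates, then $\lambda_j(uv)+\lambda_j(u)\lambda_j(v)$ is a nonzero bilinear form, and it is nonzero on at least a quarter of all pairs. Hence most $\lambda_j$ have the form $u\mapsto u_{\pi(j)}$. Define $\pi$ arbitrarily at the other indices.

Finally, let $\omega\in G_0^n$, and let $\psi$ run over the $q$ indicator functions of elements of $G_0$. For most $j$ we have $\psi(g_j(\omega))=\phi_j(\psi\circ\omega)=\psi(\omega_{\pi(j)})$ for all of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sound}]
Lemmas~\ref{lem:count}(c) and \ref{lem:round} give maps $\pi_a$ such that, for each $\omega\in G_0^n$,
\begin{equation}\label{eq:dictator}
g_{j,a}(\omega)=\omega_{\pi_a(j)}\quad\text{for all but }O(n/t)\text{ pairs }(j,a).
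\end{equation}
We check the conditions that define a good point.

(Fixed points) Apply Lemma~\ref{lem:typical}(iii) to the last two lists in \eqref{eq:lists}. By Lemma~\ref{lem:count}(b), all but $O(n/t)$ of the selected variables have the form $z'_{j,a,g_{j,a}(\omega)}$. So for each $\omega\in G_0^n$, all but $O(n/t)$ points $j$ satisfy
\[
\omega_{\pi_J(j)}=\omega_{\bar\jmath},\qquad\text{and for some }C\in\cC,\quad\omega_{\pi_a(j)}=\omega_j\ \text{ for all }a\in C.
\]
Choose $\omega$ uniformly at random. If $\pi_J(j)=j$, the first condition fails with probability at least $1/2$. If no member of $\cC$ fixes $j$, the second fails whenever $\omega_{\pi_a(j)}\ne\omega_j$ for all $a$ with $\pi_a(j)\ne j$. This has probability at least $2^{-|\Sigma|}$. There are therefore $O(n/t)$ points of either kind.

(Words) Write $A\rightsquigarrow B$ if $h(B\mid A)=O(nt^2)$. By the chain rule and Lemma~\ref{lem:typical}(i), boundedly many such relations between sets of features can be combined and composed. By \eqref{eq:known}, \eqref{eq:dictator} and Lemma~\ref{lem:typical}(ii),
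\begin{equation}\label{eq:wire}
V_\omega\rightsquigarrow(\sigma_{j,a,\omega_{\pi_a(j)}})_{j,a}\qquad\text{for every }\omega\in G_0^n.
\end{equation}

Take a word $(a_1,\dots,a_m)\in\cR$ with positions $\tau_1,\dots,\tau_m$, and put $\tau_{m+1}=\tau_1$. For $I\subseteq[n]$ define $I_{m+1}=I$ and $I_l=\pi_{a_l}^{-1}(I_{l+1})$. For $l\in[m]$, let $\varepsilon_l\in G_0$ be the unit vector at position $\tau_{l+1}$. Let $\omega^l$ be the pattern equal to $\varepsilon_l$ on $I_{l+1}$ and to $0$ elsewhere. Put
\begin{align*}
B&=\{\Delta_{j,\tau_1}:j\in I\}\cup\{z_{j,a,\varepsilon_l}:l\in[m],\ a\in\Sigma,\ j\in I_{l+1}\},\\
B'&=\{\Delta_{j,\tau_1}:j\in I\cup I_1\}\cup\{z'_{j,a,\varepsilon_l}+z'_{j,a,0}:l\in[m],\ a\in\Sigma,\ j\in\pi_a^{-1}(I_{l+1})\}.
\end{align*}
Let $V_0$ be the view of the zero pattern. We claim that $(V_0,B)\rightsquigarrow B'$.

Suppose that $(V_0,B)\rightsquigarrow(\Delta_{j,\tau_{l+1}})_{j\in I_{l+1}}$, as is the case for $l=m$. These variables, together with $V_0$ and $B$, determine $V_{\omega^l}$. Applying \eqref{eq:wire} to $0$ and to $\omega^l$ gives
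\[
(V_0,B)\rightsquigarrow\bigl(\sigma_{j,a,\varepsilon_l}+\sigma_{j,a,0}:a\in\Sigma,\ j\in\pi_a^{-1}(I_{l+1})\bigr).
\]
The components on the right include $z'_{j,a,\varepsilon_l}+z'_{j,a,0}$. For $a=a_l$ they also include $\Delta_{j,\tau_l}$ for all $j\in I_l$. Downward induction on $l$ proves the claim.

The $\varepsilon_l$ are distinct and nonzero, so $B'$ consists of distinct features of the $D_j$. By Lemmas~\ref{lem:count}(a) and \ref{lem:typical}(ii),
\[
M|B'|-O(nt)\le h(B'\mid V_0)\le h(B\mid V_0)+h(B'\mid V_0,B)\le M|B|+O(nt^2).
\]
Thus $|B'|-|B|\le O(n/t)$ for every $I$. Now choose $I$ uniformly at random. Its preimage under any map $[n]\to[n]$ has expected size $n/2$, so the second parts of $B$ and $B'$ have equal expected sizes. Therefore
\[
\tfrac14\,\#\{j:\pi_{a_m}\circ\dots\circ\pi_{a_1}(j)\ne j\}=\mathbb E\,|I_1\setminus I|=\mathbb E\bigl(|B'|-|B|\bigr)=O(n/t).
\]
Summing over $\cR$, there are $O(n/t)$ bad points in all. Take $c_*$ larger than the implied constant and the threshold of Lemma~\ref{lem:hash}.
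\end{proof}

\section{From scalar to diagonal compressions}\label{sec:classical}

The following reduction from $Q_0$ to $C_0$ applies to every tuple of Pauli matrices. A large classical code for $\bB$ will be forced to contain a large quantum code for $\bA$ inside one of its codewords.

\begin{theorem}\label{thm:classical}
From a tuple $\bA$ of Pauli matrices and an integer $r\ge1$, one can compute a tuple $\bB$ of Pauli matrices and an integer $b$ such that, for every $N$,
\begin{itemize}
\item[(a)] if $\kappa(\bA^{\otimes N})\ge2^{Nr}$, then $\alpha(\bB^{\otimes N})\ge2^{Nb}$, and
\item[(b)] if $\alpha(\bB^{\otimes N})\ge2^{N(b-1)}$, then $\kappa(\bA^{\otimes N})\ge2^{N(r-6)}$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\bA$ act on $\nu$ qubits and put $b=2r(3\nu+3r+1)$. Let $\bB$ consist of all Pauli matrices $A\otimes R\otimes B$ on $\nu+r+b$ qubits such that $A\in\bA\cup\{I\}$, and such that $B$ is diagonal if $R=I$.

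With $N$ sites, a vector in the first two registers can be written as $\psi=\sum_xW\ket x\otimes\ket x$ for a unique $2^{N\nu}\times2^{Nr}$ matrix $W$. Then
\begin{equation}\label{eq:choi}
\psi^*(A\otimes R)\psi=\tr(W^*AWR^{\mathsf T}).
\end{equation}

(a) Choose $W$ so that $\psi$ is a unit vector and $W^*AW$ is scalar for all $A\in\bA^{\otimes N}$. Consider the $2^{Nb}$ vectors $\psi\otimes\ket y$ and a member $A\otimes R\otimes B$ of $\bB^{\otimes N}$. If $R\neq I$, its compression is zero by \eqref{eq:choi}. If $R=I$, then $B$ is diagonal, and so is the compression.

(b) Let $\{v_i\}$ be a classical code of size at least $2^{N(b-1)}$. For each $i$ choose $y_i\in(\F_2^b)^N$ with $\psi_i=(I\otimes\bra{y_i})v_i\neq0$. Fix $A\in\bA^{\otimes N}$ and a Pauli matrix $R$ on the second register that is nontrivial on exactly $l$ sites.

If $y_i$ and $y_j$ agree on the other $N-l$ sites, then $A\otimes R\otimes\ket{y_i}\bra{y_j}$ lies in the span of $\bB^{\otimes N}$. For $i\ne j$ this gives $\psi_i^*(A\otimes R)\psi_j=0$. So within each of the $2^{(N-l)b}$ classes of agreeing indices, the vectors with $\psi_i^*(A\otimes R)\psi_i\ne0$ are linearly independent. At most $2^{N(\nu+r)+(N-l)b}$ indices have this property.

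There are at most $4^{N(\nu+r)}$ pairs $(A,R)$. Those with $l>N/(2r)$ account for fewer than
\[
2^{3N(\nu+r)+Nb-Nb/(2r)}=2^{N(b-1)}
\]
indices in total. Hence some $\psi=\psi_i$ makes \eqref{eq:choi} vanish for all of these pairs. At most $2^N4^{N/2}=4^N$ Pauli matrices $R$ have $l\le N/(2r)$. For the corresponding $W\ne0$, all the matrices $W^*AW$ lie in their span.

In particular, $Y=W^*W=\sum_Rc_RR$ has at most $4^N$ nonzero coefficients. By orthogonality and the Cauchy--Schwarz inequality,
\[
2^{Nr}\sum_R|c_R|^2=\tr Y^2\le\operatorname{rank}(Y)\,\|Y\|^2\le\operatorname{rank}(Y)\,4^N\sum_R|c_R|^2.
\]
So the range of $W$ has dimension at least $2^{N(r-2)}$. The compressions of $\bA^{\otimes N}$ to this range span a space of dimension at most $4^N$. Theorem~\ref{thm:KLV} now gives (b).
\end{proof}

\section{Algorithms}\label{sec:algorithms}

We now put the constructions together and derive the consequences for computing capacities.

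\begin{algorithm}[H]
\caption{Reduction from the halting problem}\label{alg:main}
\begin{algorithmic}[0]
\State \textbf{Input:} a Turing machine
\State \textbf{Output:} $\bA,r,\bB,r'$ as in Theorem~\ref{thm:main}
\State Compute the permutation system and the number $\delta$ of Corollary~\ref{cor:perm}.
\State Compute $c_*$ as in Theorem~\ref{thm:sound} and choose an integer $t>c_*/\delta$.
\State Apply Theorem~\ref{thm:tests} to $\cT_t$ to obtain $\bA$ and $r$.
\State Apply Theorem~\ref{thm:classical} to $\bA^{\otimes7}$ and $7r+7$ to obtain $\bB$ and $b$.
\State \Return $\bA$, $r$, $\bB$, and $r'=b-1$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose the machine halts. By Corollary~\ref{cor:perm}, Proposition~\ref{prop:complete} and Theorem~\ref{thm:tests}(a), we have $\kappa(\bA^{\otimes N})\ge2^{N(r+1)}$ for some $N$. So $Q_0(\bA)\ge r+1$. Also $\kappa(\bA^{\otimes7N})\ge2^{N(7r+7)}$, and Theorem~\ref{thm:classical}(a) gives $C_0(\bB)\ge b$.

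Suppose the machine does not halt. If $Q_0(\bA)>r$, then $\kappa(\bA^{\otimes N})\ge2^{Nr}$ for some $N$. Theorems~\ref{thm:tests}(b) and \ref{thm:sound} then give maps with fewer than $\delta n$ bad points, contradicting Corollary~\ref{cor:perm}. Hence $Q_0(\bA)\le r$. If $C_0(\bB)>b-1$, then Theorem~\ref{thm:classical}(b) gives $7Q_0(\bA)=Q_0(\bA^{\otimes7})\ge7r+1$, which is again a contradiction.
\end{proof}

\begin{corollary}\label{cor:no}
Fix $c>0$. For each of the capacities $Q_0$ and $C_0$, no algorithm does any of the following for all tuples of Pauli matrices:
\begin{itemize}
\item[(i)] approximate the capacity with additive error at most $c$,
\item[(ii)] find a block length $N$ at which the best rate is within $c$ of the capacity, or
\item[(iii)] list rational upper bounds that converge to the capacity.
\end{itemize}
\end{corollary}

\begin{proof}
Passing to the $l$th tensor power multiplies both capacities by $l$. Taking $l>2c$ in this way, (i) would decide the halting problem by Theorem~\ref{thm:main}. For each $N$, the numbers $\kappa(\bA^{\otimes N})$ and $\alpha(\bA^{\otimes N})$ are computable by quantifier elimination. They give lower bounds that converge to the capacities. An algorithm for (ii) or (iii) would therefore give one for (i).
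\end{proof}

\section{Examples}\label{sec:examples}

The first example realizes our tuples by simple channels. It shows that the difficulty comes from requiring the error to be exactly zero.

\begin{example}\label{ex:channel}
Let $A_1,\dots,A_m$ be non-identity Pauli matrices on $\nu$ qubits, and consider the channel
\[
\varrho\ \longmapsto\ \frac1{2m}\sum_{i=1}^m\ket i\bra i\otimes(\varrho+A_i\varrho A_i).
\]
It picks an index $i$, reports it to the receiver, and applies $A_i$ with probability $1/2$. The products of its Kraus operators have the same span as $I,A_1,\dots,A_m$. Its zero-error capacities are therefore $Q_0(\bA)$ and $C_0(\bA)$, and both are uncomputable on this family.

The environment learns only $i$ and the outcome of measuring $A_i$. The receiver can reproduce both, so the channel is degradable. By \cite{DS}, its vanishing-error quantum capacity is the maximal coherent information of one use. Here the coherent information is the average entropy of the state left after that measurement. This is at most $\nu-1$, with equality for the maximally mixed input. So the vanishing-error quantum capacity equals $\nu-1$ for every channel in the family.
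\end{example}

The second example explains the auxiliary qubits in Theorem~\ref{thm:tests}.

\begin{example}
Take a single test on $\F_2^d$ with $f=0$ and $e$ the identity, and omit the extra coordinates and the auxiliary qubits. The resulting tuple consists of all Pauli matrices. Let $P$ project onto the line spanned by $\sum_x\ket x$. This is a code of rate zero, and its distribution $p$ is uniform. Yet $h_x(f)-h_x(e)=-dN$, which is far below zero when $d$ is large. The cause is that $P$ compresses every $X^v$ to $1$, so the isometries $W_{v,y}$ overlap heavily. The auxiliary qubits prevent this. By \eqref{eq:vanish}, they confine $\Lambda_k(\bA^{\otimes N})$ to a prescribed coordinate subspace once $k$ is large.
\end{example}

\end{document}
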